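\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dd}{\mathsf d}
\newcommand{\Bo}{\mathfrak B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\reg}{\nabla^{\rm reg}}

\begin{document}
\sloppy

\begin{center}
{\large\bf Borel summability of the topological string on toric Calabi--Yau threefolds, by determinantal formulas and exponential networks}
\end{center}
\begin{center}
Claude\\
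Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}:
We prove that the genus expansion produced by the topological recursion on a mirror curve in $\CC^*\times\CC^*$, of any genus and any degree, is Borel summable in all directions outside a set of Hausdorff dimension zero. Its Borel transform is holomorphic in the plane cut along a locally finite family of rays, each starting at a period of the curve. Similar statements hold for the correlation functions. In particular, near the large radius limit, the Gromov--Witten free energy of every smooth semi-projective toric Calabi--Yau threefold is Borel summable in almost every direction. The proof builds a $\tau$-function from a smoothed exponential network and cancels the anomaly caused by the logarithm.

\tableofcontents

\section{Introduction}

We study the formal series
\begin{equation}\label{F}
F(\hbar)=\sum_{g\geq2}F^{(g)}\hbar^{2g-2}
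\end{equation}
that the topological recursion \cite{EO} attaches to an algebraic curve in $\CC^*\times\CC^*$ with the one-form $\log Y\,dX/X$. By the remodeling theorem \cite{BKMP,EO15,FLZ}, the Gromov--Witten free energies of toric Calabi--Yau threefolds are series of this type. Their coefficients grow at most like $(2g)!$, up to an exponential factor \cite{BEG}, so the Borel transform converges in a small disc.

The resurgent approach to topological strings rests on two expectations. The series \eqref{F} should be Borel summable in generic directions, and its Borel singularities should lie at periods of the curve, which are the central charges of D-branes \cite{DMP,CESV,GM,IM}. There is extensive numerical evidence for this, see \cite{DK} for recent work. There are proofs when the $F^{(g)}$ are known in closed form, as for the resolved conifold \cite{PS,ASTT}. To our knowledge there is none for a threefold with a compact divisor, not even for local $\mathbb P^2$. In this article we prove the first expectation, and we prove that the Borel transform is holomorphic outside cuts starting at periods (Theorem \ref{main}).

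Our starting point is the work of Marchal, Eynard and Berg\`ere \cite{MEB}. Using the determinantal formulas of \cite{BE} and uniqueness for the loop equations, they identified the recursion on one curve with the expansion of a Painlev\'e 5 $\tau$-function, and they pointed to mirror symmetry and $A$-polynomial curves as further targets. Borel summability of Painlev\'e expansions of this kind is established in \cite{P6}. For a mirror curve there is no such differential equation to start from, so we construct the analytic objects from the curve itself. The argument has five steps.
\begin{enumerate}
\item On the formal side, we write the correlation functions and $F$ as averages of determinantal formulas over a torus of line bundles.
\item On the analytic side, we attach Airy functions to the branch points and let their Stokes lines scatter. This gives a smoothed exponential network. We show that only periods obstruct its construction.
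\item The network defines a $\bar\partial$-problem and the logarithmic derivative of a $\tau$-function. Since $\log Y$ is multivalued, the usual formula for this derivative changes when the network is deformed. We compute this anomaly and cancel it.
\item Comparing the networks on the two sides of a ray continues the Borel transform along that ray.
\item The number of walls grows at most exponentially with their mass. Combined with the boundedness of the Cauchy integral on regular curves, this gives the exponential bound needed for summability.
\end{enumerate}

Several ideas come from earlier work. Spectral networks and their mass filtration are due to \cite{GMN}, and a generic existence theorem is proved in \cite{Kuw}. Exponential networks were introduced in \cite{ESW,BLR} and related to Borel singularities in \cite{GHN}. A free fermion formula for $\tau$-functions on a spectral network is proposed in \cite{HN}. The description of scattering diagrams by a Maurer--Cartan equation goes back to \cite{Fuk,CLM}.

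\section{Reminder about the topological recursion, and main result}

\subsection{Mirror curves}

Let $\Sigma$ be a compact connected Riemann surface of genus $\mathfrak g\geq0$, with a symplectic basis of cycles $(\mathcal A_j,\mathcal B_j)$. Let $B$ be the fundamental bidifferential normalized on the $\mathcal A_j$. Given non-constant meromorphic functions $X,Y$, we put
\[
\Sigma^\circ=X^{-1}(\CC^*),\qquad x=\log X,\qquad y=\log Y,\qquad \lambda=y\,dx .
\]
We call these data a \emph{mirror curve} when the following hold.

\medskip
\noindent\underline{Hypothesis 1}: $(X,Y)$ embeds $\Sigma^\circ$ in $\CC^*\times\CC^*$.

\noindent\underline{Hypothesis 2}: The zeros of $dx$ are simple.

\noindent\underline{Hypothesis 3}: If $p,q$ are distinct sheets of $X$, then $Y(p)/Y(q)$ does not tend to $1$ as $X\to0$ or as $X\to\infty$.
\medskip

For example, the mirror $1+X+Y+Q/(XY)=0$ of local $\mathbb P^2$ satisfies them for every $Q\neq0,-1/27$.

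The zeros $a$ of $dx$ are the \emph{ramification points}, and their images $b=X(a)$ are the \emph{branch values}. Near $a$, let $\sigma$ be the involution preserving $X$, and let $\varphi$ be a primitive of $\lambda$. The recursion starts from $W^{(0)}_2=B$ and reads
\begin{align*}
W^{(g)}_{n+1}(p_0,I)&=\sum_a\Res_{p\to a}\frac{\int_{\sigma p}^pB(p_0,\cdot)}{2(\lambda(p)-\lambda(\sigma p))}
\Big(W^{(g-1)}_{n+2}(p,\sigma p,I)\\
&\hspace{3.5cm}+{\sum}'\,W^{(g_1)}_{1+|I_1|}(p,I_1)\,W^{(g_2)}_{1+|I_2|}(\sigma p,I_2)\Big),\\
F^{(g)}&=\frac1{2-2g}\sum_a\Res_a\varphi\,W^{(g)}_1 .
\end{align*}
Here $\sum'$ runs over $g_1+g_2=g$ and $I_1\sqcup I_2=I$, omitting the terms containing $W_1^{(0)}$. We set $W_n=\sum_g\hbar^{2g-2+n}W^{(g)}_n$, again without $W^{(0)}_1$.

The \emph{period group} $\Gamma\subset\CC$ is generated by $4\pi^2$ and by the integrals $\oint\lambda$ over closed paths in $\Sigma^\circ$ along which $y$ is single-valued.

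\subsection{Statement}

The Borel transform of $f=\sum_{k\geq0}f_k\hbar^k$ is $\Bo f(\zeta)=\sum_{k\geq1}f_k\zeta^{k-1}/(k-1)!$.

\begin{theorem}\label{main}
For every mirror curve the following hold.
\begin{enumerate}
\item[(i)] There is a closed discrete set $\Omega\subset\CC$, contained in $\Gamma\setminus\{0\}$, such that $\Bo F$ extends holomorphically to $\CC\setminus\bigcup_{\omega\in\Omega}[1,\infty)\,\omega$.
\item[(ii)] For every $\theta$ outside a set of Hausdorff dimension zero, the ray $e^{i\theta}\mathbb R_+$ avoids $\Omega$, and $|\Bo F(te^{i\theta})|\leq C_\theta e^{C_\theta t}$ for all $t\geq0$.
\end{enumerate}
The same holds for $W_n(p_1,\dots,p_n)$ at distinct points $p_i\in\Sigma^\circ$ not lying over branch values. In that case $\Gamma$ is enlarged by the integrals $\int_q^p\lambda$ with $X(p)=X(q)\in\{X(p_1),\dots,X(p_n)\}$.
\end{theorem}

Thus $\int_0^{e^{i\theta}\infty}e^{-\zeta/\hbar}\,\Bo F(\zeta)\,d\zeta$ is holomorphic in the disc $\Re(e^{i\theta}/\hbar)>C_\theta$, and has the asymptotic expansion \eqref{F}.

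\begin{corollary}
Let $F_g^{\rm GW}$ be the Gromov--Witten potentials of a smooth semi-projective toric Calabi--Yau threefold, at K\"ahler parameters close to the large radius limit. Then (i) and (ii) hold for $\sum_{g\geq2}F^{\rm GW}_gg_s^{2g-2}$, viewed as a series in $\hbar=ig_s$.
\end{corollary}

\begin{proof}
The remodeling theorem \cite{EO15,FLZ} states that $F^{\rm GW}_g=(-1)^{g-1}F^{(g)}$ for $g\geq2$, under the mirror map. The curve is taken with a generic integer framing $X\to XY^f$, and its $\mathcal A$-cycles vanish at large radius. We check the hypotheses.

The curve is smooth and meets the toric boundary transversally. For a generic framing every puncture is a zero or a pole of $X$, which gives Hypothesis 1. At large radius the curve degenerates into pairs of pants, each carrying one simple zero of $dx$. This gives Hypothesis 2. Two sheets with $Y(p)/Y(q)\to1$ have the same leading Puiseux term, so they end at the same point of the toric boundary. By transversality, the orders of $X$ and $Y$ there are coprime. Hence distinct sheets through that point have distinct leading terms, which gives Hypothesis 3.
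\end{proof}

From now on $u=1/\hbar$. The $X(p_i)$ are called \emph{marked values}; there are none when we deal with $F$. The set $\cS$ consists of $0$, $\infty$, the branch values and the marked values, and $U=\mathbb P^1\setminus\cS$.

\section{Formal side: determinantal formulas}

\subsection{The Szeg\H{o} kernel and the Airy series}

Let $\Theta$ be the Riemann theta function, $\mathsf w$ the vector of normalized holomorphic forms and $\mathsf e$ the prime form \cite{Fay}. For $\nu\in\CC^{\mathfrak g}$ with $\Theta(\nu)\neq0$, put
\[
S(p,q)=\frac{\Theta(\nu+\int_q^p\mathsf w)}{\Theta(\nu)\,\mathsf e(p,q)} .
\]
This is the Cauchy kernel of a line bundle $\mathcal L$ without cohomology, the product of a spin bundle and a flat bundle. Therefore $E=X_*\mathcal L\otimes K_{\mathbb P^1}^{-1/2}$ is a trivial bundle (compare \cite{Kor}). We fix a trivialization, locally holomorphic in $\nu$, and regard endomorphisms of $E$ as matrices.

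Over $U$, the bundle $E$ is the sum of lines $E_p$ indexed by the sheets. Division by $\sqrt{dX}$ gives these lines a flat connection $\nabla_0$, with local monodromies of finite order. The $(p,q)$ entry of a matrix means its component $E_q\to E_p$. By uniqueness of the Cauchy kernel, $S(p,q)$ is the $(p,q)$ entry of the scalar matrix $\sqrt{dX\,dX'}/(X-X')$.

Let $\Delta_b$ be a small disc around a branch value $b$. Choose $y$ and $\varphi$ near each point above $b$. Multiplication by $\lambda$ and by $\varphi$ defines holomorphic matrices on $\Delta_b$, denoted $\Lambda$ and $\varphi$. Near a ramification point define $z$ and $t$ by
\[
\int_{\sigma p}^p\lambda=\tfrac43z^3,\qquad t=z^2 .
\]
Then $t$ is a coordinate on $\Delta_b$. The corresponding rank two block of $E$ has the holomorphic basis $z^{-1/2},z^{1/2}$. Let $\reg$ be the connection for which these bases are flat, and which equals $\nabla_0$ on unramified sheets. On a rank two block, $\reg+u\Lambda$ is, up to a scalar, the Airy connection
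$d+u\left(\begin{smallmatrix}0&t\\1&0\end{smallmatrix}\right)dt$.

The asymptotic series of the Airy functions give a block diagonal series $\hat P=1+O(1/u)$, with coefficients meromorphic at $b$, such that
\begin{equation}\label{Phat}
(\reg+u\Lambda)\,\hat P=\hat P\,(\nabla_0+u\Lambda).
\end{equation}
In flat frames of the lines $E_p$, its entries are series in $1/(uz^3)$. So $u\partial_u$ acts on them as $\frac23t\partial_t$, and \eqref{Phat} gives
\begin{equation}\label{Pu}
(\partial_u\hat P)\hat P^{-1}-\hat P\varphi\hat P^{-1}\quad\text{is holomorphic at }b .
\end{equation}

\subsection{Averaging over line bundles}

Removing principal parts order by order gives a unique series $\hat\Phi(X)=1+O(1/u)$ with the following properties. Its coefficients are rational matrices with poles only at the branch values, $\hat\Phi(\infty)=1$, and $\hat P\hat\Phi$ is holomorphic at each branch value. Put
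\[
K(p,q)=\big[\hat\Phi(X)\hat\Phi(X')^{-1}\big]_{pq}\frac{\sqrt{dX\,dX'}}{X-X'},\qquad
\hat J=(\nabla_0\hat\Phi)\hat\Phi^{-1}.
\]
Let $\cW_n(p_1,\dots,p_n)=\det K(p_i,p_j)$, where $K(p,p)$ means the regular part $\hat J_{pp}$. Finally define
\begin{equation}\label{mhat}
\hat m=\sum_a\Res_a\varphi\,\cW_1=\sum_{k\geq1}m_k(\nu)u^{-k},\qquad
\tau=\Theta(\nu)\exp\sum_{k\geq2}\frac{m_k(\nu)}{1-k}u^{1-k}.
\end{equation}

\begin{proposition}\label{formal}
The coefficients of $\tau$ and of $\tau\cW_n$ are entire and $\ZZ^{\mathfrak g}$-periodic in $\nu$. Write
$\langle f\rangle=\int_{[0,1]^{\mathfrak g}}\tau f\,d\nu\big/\int_{[0,1]^{\mathfrak g}}\tau\,d\nu$.
Then the $W_n$ are the cumulants of the $\langle\cW_n\rangle$. In particular $\langle\hat m\rangle=\partial_uF+{\rm const}/u$.
\end{proposition}

This is a form of the known relation between determinantal formulas and the non-perturbative partition function \cite{EM,BoE,ABDKS}. Appendix \ref{AppA} gives a direct proof of the version we need.

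\section{Analytic side: exponential networks}

\subsection{Exponents and trees}

An \emph{exponent} at a point of $U$ is a triple $(p,q,\zeta)$. Here $p,q$ are sheets, possibly equal, and $\zeta$ is a germ of the form
\[
\zeta(X)=\int_q^p\lambda+4\pi^2k,\qquad k\in\ZZ,
\]
for some path in $\Sigma^\circ$ and some determination of $y$ along it. We have $d\zeta=v\,dx$ with $e^v=Y(p)/Y(q)$.
\begin{itemize}
\item The exponent is \emph{null} if $v\equiv0$. Then $p=q$, and $\zeta$ is a constant in $\Gamma$. Otherwise $v$ has no zero in $U$, by Hypothesis 1.
\item At a branch value $b$ the limits $v(b)$ and $\zeta(b)$ exist. If $v(b)=0$, the path closes up and $\zeta(b)\in\Gamma$.
\item The \emph{primary} exponents are $(p,\sigma p,\frac43z^3)$, near the ramification points.
\item The \emph{composition} of $(p,q,\zeta)$ and $(q,r,\zeta')$ is $(p,r,\zeta+\zeta')$. It is an exponent, because a change of determination of $y$ alters $\zeta$ by an element of $4\pi^2\ZZ$.
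\end{itemize}

Let $\cC$ be a thin open cone with axis $e^{i\theta}\mathbb R_+$. The \emph{mass} of an exponent is $\ell=\Re(e^{-i\theta}\zeta)$. An \emph{edge} is a piecewise smooth path in $U$ along which an exponent is continued so that the derivative of $\zeta$ lies in $\cC$. Constant paths are also allowed as edges.

A \emph{tree} is a finite rooted binary tree of edges. Its leaves are non-constant edges issuing from branch values with primary exponents. At each vertex, the outgoing exponent is the composition of the two incoming ones. Let $\cU_\cC$ be the set of exponents at the roots of trees. On $\cU_\cC$ we have $\zeta\in\cC$, and the total length $\int|d\zeta|$ of a tree is at most $2\ell$.

\begin{lemma}\label{trees}
Fix $\delta>0$. There are increasing finite sets $\Omega_M\subset\Gamma\setminus\{0\}$, $M>0$, and a set of \emph{good} directions whose complement has Hausdorff dimension zero, with the following properties.
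\begin{enumerate}
\item[(a)] Suppose that
\begin{equation}\label{free}
\overline\cC\cap\{\ell\leq M\}\cap\Omega_M=\emptyset .
\end{equation}
Then $\cU_\cC\cap\{\ell\leq M\}$ contains no null exponent. It involves finitely many exponents on each member of a fixed finite cover of $U$ by simply connected open sets, called \emph{cells}. Its elements with $\ell\geq\delta$ stay away from $0$, $\infty$, the marked values, and those branch values at which their $v$ vanishes.
\item[(b)] If $\theta_0$ is good, there are $C,D$ with the following property for every integer $M\geq1$. If $\cC\subset\{|\arg\zeta-\theta_0|\leq e^{-DM}\}$, then \eqref{free} holds. Moreover a tree of mass $\ell\in[\delta,M]$ has at most $C\ell$ leaves, and its root is at spherical distance at least $e^{-C\ell}$ from $\cS$.
\end{enumerate}
\end{lemma}

The proof is in appendix \ref{AppB}. For the rest of this section we assume \eqref{free}, and we fix $M'<M_1<M_2<M$. We also fix a smooth family $(\theta_s,\beta_s)$, $s\in[0,1]$. Here $\theta_s$ is a direction of $\cC$, and $\beta_s$ is a smooth probability density compactly supported in the directions of $\cC$. A \emph{slice} is a set $s={\rm const}$.

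\subsection{Smoothed Stokes lines}

A \emph{wall form} on $U\times[0,1]$ is, over each cell, a finite sum $f=\sum f_\zeta e^{-u\zeta}$ over exponents $(p,q,\zeta)$. Each $f_\zeta$ is a smooth form with values in ${\rm Hom}(E_q,E_p)$, independent of $u$. Wall forms make a graded algebra, on which $\nabla_0=\dd+\dd'$ with
\[
\dd f=\sum(\nabla_0f_\zeta)\,e^{-u\zeta},\qquad \dd'f=-u\sum d\zeta\wedge f_\zeta\,e^{-u\zeta}.
\]
Note that $\dd^2=0$ and that $\dd'f$ is a multiple of $dx$.

Let $P^\vartheta$ be the Borel sum of $\hat P$ in the direction $\vartheta$, and put $P=\int P^\vartheta\beta_s(\vartheta)\,d\vartheta$. We use the classical Stokes phenomenon of the Airy functions. At a given $X$, the sum $P^\vartheta$ changes only when $\vartheta$ crosses the argument of a primary exponent $\zeta$. It is then multiplied on the right by $1+\mathsf s\,e^{-u\zeta}$, where $\mathsf s$ is a flat section of ${\rm Hom}(E_{\sigma p},E_p)$ independent of $u$.

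Let $\Psi$ be the fundamental solution of $\reg+u\Lambda$ on $\Delta_b$ that equals $P^\vartheta e^{-u\varphi}$, in a flat frame, in one Stokes sector. Then
\[
P=\Psi h,\qquad h=h_0\,e^{u\varphi},
\]
where $h_0$ is smooth away from $b$ and independent of $u$. Consequently
\begin{equation}\label{prim}
P(\nabla_0+u\Lambda+A^{\rm pr})P^{-1}=\reg+u\Lambda,\qquad
A^{\rm pr}=\sum_{\zeta\ \rm primary}d\Big(\int_{\vartheta>\arg\zeta}\beta_s\Big)\,\mathsf s\,e^{-u\zeta}.
\end{equation}
The wall form $A^{\rm pr}$ satisfies $\dd A^{\rm pr}=A^{\rm pr}\wedge A^{\rm pr}=0$. Suppose that $\Re(ue^{i\vartheta})\geq R\geq1$ on the support of $\beta_s$. The Airy asymptotics then give, uniformly in $\beta_s$,
\begin{equation}\label{Pbound}
|P^{\pm1}|\leq C|X-b|^{-1},\qquad P=1+O(1/R)\ \text{ on compact annuli around }b .
\end{equation}

Fix cutoffs $\chi_b$, supported in $\Delta_b$ and equal to $1$ near $b$, and set $A^0=\sum_b\chi_bA^{\rm pr}$. We choose $\delta$ so that $\ell\geq\delta$ on the support of $A^{\rm pr}$ wherever $\chi_b\neq1$.

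If $f$ is a wall form, the exponents $\zeta-\varphi(p)+\varphi(q)$ of $hfh^{-1}$ are affine functions of $x$. We call $f$ \emph{regular} if the coefficient of each exponential in $hfh^{-1}$ extends smoothly across $b$, for every $b$. This notion lets walls pass through branch values. It is the reason why only closed periods appear in Theorem \ref{main}.

\subsection{The Maurer--Cartan equation}

\begin{proposition}\label{MC}
There is a regular wall one-form $A'$, vanishing almost everywhere outside $\cU_\cC\cap\{\delta\leq\ell\leq M\}$, such that for $A=A^0+A'$ the form
\[
\mathsf R=\dd A+A\wedge A
\]
is supported in $\{\ell\geq M_1\}$. The restriction of $A$ to a slice depends on the family only through $(\theta_s,\beta_s)$. If these data lie in a given open subcone $\cC'$, we may arrange that the restriction vanishes almost everywhere outside $\cU_{\cC'}$.
\end{proposition}

\begin{proof}
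\underline{A vector field}. Let $\rho>0$ be small, and let $\Delta(\rho)$ be the union of the discs of radius $\rho$ around the branch values. Let $\chi_\rho$ be a standard cutoff, equal to $1$ on $\Delta(\rho)$ and supported in $\Delta(2\rho)$. Put $\varphi^-=\frac23z^3$ on ramified sheets and $\varphi^-=0$ on the others, and define
\[
\tilde\zeta=\zeta-\chi_{2\rho}\,\big(\varphi^-(p)-\varphi^-(q)\big),\qquad \tilde\ell=\Re(e^{-i\theta}\tilde\zeta).
\]
This is additive under composition. We have $\tilde\zeta-\zeta=O(\rho^{3/2})$ and $d\tilde\zeta-d\zeta=O(\rho^{1/2})$. In $\Delta(2\rho)$, the function $\tilde\zeta$ is holomorphic across $b$, and composition with primary exponents does not change it.

We work on $\{\tilde\ell<M_2\}$. Call a wall form there \emph{admissible} if it is regular and vanishes almost everywhere outside $\cU_\cC\cap\{\ell\geq\delta\}$. Admissible forms are stable under products, under the bracket with $(1-\chi_\rho)A^0$, and under
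\[
\dd_0=\dd+[\chi_\rho A^0,\,\cdot\,].
\]
For the last assertion, note that conjugation by $h$ turns $\dd_0$ into $\dd$ in $\Delta(\rho)$.

For each exponent define a vector field $V$, tangent to the slices, by $d\tilde\zeta(V)=e^{i\theta_s}$. By Lemma \ref{trees}(a), $|v|$ is bounded below on the support of admissible forms. Hence $V$ is smooth there, also at the branch values, and $d\zeta(V)=e^{i\theta_s}+O(\rho^{1/2})$. So the trajectories of $V$ in $U$ are edges.

\medskip
\noindent\underline{A homotopy}. Let $\iota$ be contraction with $V$, and put $\mathsf L=\dd_0\iota+\iota\dd_0$. This operator commutes with $\iota$. The exponents coupled by $\chi_\rho A^0$ have the same $V$, so $\mathsf L$ is the Lie derivative along $V$ plus $[\chi_\rho A^0(V),\cdot]$. In $\Delta(\rho)$, conjugation by $h$ reduces it to the Lie derivative.

The transport equation $\partial_rf+\mathsf Lf=0$ therefore defines a semigroup $e^{-r\mathsf L}$ that preserves regularity. Almost every trajectory misses the branch values. Along such a trajectory the solution is a Dyson series, whose terms are obtained by following edges and composing with leaves. Thus $e^{-r\mathsf L}$ preserves admissibility, and it preserves lower bounds for $\ell$ on supports. It vanishes for $r>2M$, because $V\tilde\ell\geq1/2$. Hence $\mathsf L$ is invertible on admissible forms, and we set
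\[
H=\mathsf L^{-1}\iota=\int_0^\infty e^{-r\mathsf L}\,\iota\,dr .
\]

\noindent\underline{The solution}. The form $\dd A^0$ is admissible. Consider the equation
\begin{equation}\label{fix}
A'=-H\big(\dd A^0+[(1-\chi_\rho)A^0,A']+A'\wedge A'\big).
\end{equation}
Each of the last two terms raises the mass by a fixed positive amount. Iteration therefore stabilizes after finitely many steps, at a solution.

This solution satisfies $\iota A'=0$, hence $\iota\dd_0A'=\mathsf LA'$. By \eqref{fix} this means $\iota\mathsf R=0$. The Bianchi identity $\dd\mathsf R+[A,\mathsf R]=0$ now gives $\mathsf R=-H[A-\chi_\rho A^0,\mathsf R]$. The right side raises the mass, so $\mathsf R=0$.

Finally multiply $A'$ by a cutoff function of $\tilde\ell$, equal to $1$ slightly beyond $M_1$ and to $0$ near $M_2$, and extend by zero. All the operations commute with restriction to slices. The last assertion holds as soon as $\rho$ is so small that $d\zeta(V)\in\cC'$.
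\end{proof}

Below, $\rho$ is taken as small as needed, independently of $u$.

\subsection{The $\bar\partial$-problem}

Put $G=1+\sum_b\chi_b(P-1)$, and write in the trivialization of $E$
\[
G(\nabla_0+A)G^{-1}=d+\alpha_X\,dX+\alpha\,d\bar X+\alpha_s\,ds .
\]
Where $\chi_b=1$, equation \eqref{prim} shows that this connection equals
\[
\reg+u\Lambda-uP\Lambda P^{-1}+\Psi(hA'h^{-1})\Psi^{-1}.
\]
So $\alpha$ and $\alpha_s$ are smooth, have compact support in $\CC^*$, and vanish near the marked values.

Let $u\to\infty$ in a closed sector on which $\Re(u\zeta)\geq c|u\zeta|$ for all $\zeta$ in the cone of the slice. Then $PA'P^{-1}$ is exponentially small. Indeed its exponents have mass at least $\delta$, and in $\Delta(\rho)$ the Airy functions cost at most a factor $|u|^Ce^{C|u|\rho^{3/2}}$. Hence $\alpha=O(1/u)$, with all its derivatives. For large $|u|$ there is thus a unique smooth invertible solution of
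\begin{equation}\label{dbar}
(\partial_{\bar X}+\alpha)\tilde\Phi=0,\qquad\tilde\Phi(\infty)=1 .
\end{equation}
It is holomorphic in $u$, and bounded with its derivatives. We put
\[
\Phi=G^{-1}\tilde\Phi,\qquad\nabla=\nabla_0+A,\qquad J=(\nabla\Phi)\Phi^{-1}.
\]

On the ray $u\in e^{-i\theta}\mathbb R_+$, call a quantity \emph{negligible} if it is $O(e^{-M''|u|})$, with its derivatives, for some $M''>M'$. We write $\equiv$ for equality up to negligible terms. For instance $G\mathsf RG^{-1}\equiv0$.

The curvature of $\nabla$ is $\mathsf R+\dd'A$, and its $d\bar X\wedge ds$ component comes from $\mathsf R$ alone. So $\psi=(\partial_s+\alpha_s)\tilde\Phi$ satisfies $(\partial_{\bar X}+\alpha)\psi\equiv0$ and $\psi(\infty)=0$. It follows that $\psi\equiv0$. Since the connection $\nabla-J$ is flat, we obtain
\begin{equation}\label{J}
J\equiv\text{a multiple of }dx,\qquad \nabla J=\mathsf R+\dd'A+J\wedge J\equiv\dd'A .
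\end{equation}

\subsection{The anomaly and its cancellation}

The usual expression for $\partial_u\log\tau$ is the integral of the Malgrange form $\Tr(J\wedge\partial_uA)$, see \cite{Ber}. Here this form is not closed. The cause is the non-null exponents with $p=q$, which exist because $y$ is multivalued. We now correct it.

Call \emph{charts} the cells and the discs $\Delta_b$. Complete the $\chi_b$ to a partition of unity $(\chi_k)$ subordinate to the charts, with derivatives growing polynomially near $\cS$. On each chart choose a diagonal matrix $\varphi_k$ of primitives of $\lambda$, and put $\Lambda_k=d\varphi_k$.

The exponents of $A_k=e^{u\varphi_k}Ae^{-u\varphi_k}$ are affine in $x$. Let $N$ and $Z$ be the derivations that multiply $e^{-u(c_1x+c_0)}$ by $c_1$ and by $c_0$ respectively. Define
\begin{align*}
\mu_k&=\Tr\big((J+u\Lambda_k)\wedge(\partial_uA+[\varphi_k,A])\big),\\
\kappa_k&=u\Tr(\Lambda_k\wedge\partial_uA)-\Tr(\varphi_k\,\dd'A),\\
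\Xi_k&=\Tr(NA_k\wedge ZA_k).
\end{align*}
The form $\Xi_k$ does not depend on the branch of $x$, because $\Tr(NA_k\wedge NA_k)=0$. On $\Delta_b$, the form $A^{\rm pr}$ drops out of $\partial_uA+[\varphi_b,A]$, of $NA_b$ and of $ZA_b$. Moreover
\[
P(J+u\Lambda)P^{-1}=\big((\reg+u\Lambda+PA'P^{-1})\tilde\Phi\big)\tilde\Phi^{-1}\quad\text{near }b .
\]
Hence $\mu_b$ and $\Xi_b$ are smooth across $b$. We need three identities.

\medskip
\noindent\underline{First identity}. We have $\mu_k=\Tr(J_k\wedge\partial_uA_k)$, where $J_k=e^{u\varphi_k}(J+u\Lambda_k)e^{-u\varphi_k}$. The curvature of $\nabla_0+A_k$ is $-u\,dx\wedge NA_k$ plus a conjugate of $\mathsf R$. As in \eqref{J}, the covariant derivative of $J_k$ is this curvature plus $J_k\wedge J_k$. The covariant derivative of $\partial_uA_k$ is the $u$-derivative of this curvature. Products of two multiples of $dx$ vanish, and $\partial_uA_k=-(xN+Z)A_k$. Therefore
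\begin{equation}\label{id1}
d\mu_k\equiv u\,dx\wedge\Xi_k .
\end{equation}

\noindent\underline{Second identity}. By \eqref{J}, $d\Tr(\varphi_kJ)\equiv\Tr(J\wedge[\varphi_k,A])+\Tr(\varphi_k\dd'A)$. So, away from the branch values,
\begin{equation}\label{id2}
\mu_k\equiv\Tr(J\wedge\partial_uA)+\kappa_k+d\Tr(\varphi_kJ).
\end{equation}

\noindent\underline{Third identity}. On an overlap we have $\varphi_k-\varphi_l=nx+c$, with locally constant diagonal matrices $n,c$. Put $\xi_{kl}=\Tr(c\,NA_l-n\,ZA_l)$. This involves only the diagonal part of $A$, and $\xi_{jk}+\xi_{kl}=\xi_{jl}$. We claim that
\begin{equation}\label{id3}
\kappa_k-\kappa_l=u\,dx\wedge\xi_{kl},\qquad\text{and for }\ell<M_1:\quad\dd\Xi_l=0,\quad\Xi_k-\Xi_l=-\dd\xi_{kl}.
\end{equation}
The first equation follows from $\kappa_k=u\sum(\varphi_k(p)\,d\zeta-\zeta\,d\varphi_k(p))\wedge A_\zeta e^{-u\zeta}$, where the sum is over the exponents with $p=q$.

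For the others, let $\mathsf D=\dd+[A_l,\cdot]$. Applying $N$ and $Z$ to the Maurer--Cartan equation gives $\mathsf DNA_l=\mathsf DZA_l=0$, so $\dd\Xi_l=0$. Up to a common conjugation, $NA_k$ and $ZA_k$ equal $NA_l+\mathsf Dn$ and $ZA_l+\mathsf Dc$. Hence
\[
\Xi_k-\Xi_l=\dd\Tr(n\,ZA_l-c\,NA_l+n\,\mathsf Dc),
\]
and $\Tr(n\,\mathsf Dc)=\Tr(n[A_l,c])=0$. This proves \eqref{id3}.

\medskip
By \eqref{id3}, on $\{\ell<M_1\}$ the scalar form
\begin{equation}\label{Xi}
\Xi=\Xi_l-\dd\sum_k\chi_k\xi_{kl}=\sum_k\chi_k\Xi_k-\sum_kd\chi_k\wedge\xi_{kl}
\end{equation}
is independent of $l$ and $\dd$-closed. Its exponents are affine in $x$ and have mass at least $\delta$. Their slopes are non-zero, since no null exponent occurs.

For such scalar forms, define $H$ by contraction and transport along the field $V$ with $d\zeta(V)=e^{i\theta_s}$. This flow is a translation in $x$, so it is not affected by the branch values. Cartan's formula gives $\dd H\Xi=\Xi$. Let $\Upsilon$ be $H\Xi$ multiplied by a cutoff function of $\ell$, equal to $1$ slightly beyond $M'$ and to $0$ near $M_1$. We define
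\begin{equation}\label{mu}
\mu=\sum_b\big(\chi_b\mu_b+d\chi_b\wedge\Tr(\varphi_bJ)\big)+\sum_{k\ \rm cell}\chi_k\big(\Tr(J\wedge\partial_uA)+\kappa_k\big)+u\,dx\wedge\Upsilon .
\end{equation}
This is a smooth two-form with compact support in $\CC^*\times[0,1]$. The \emph{observables} of a slice are the function
\[
m(u)=-\frac1{2\pi i}\int_{\CC^*\times\{s\}}\mu
\]
and the entries of $\Phi-1$ and $\partial_X\Phi$ at the marked values. The \emph{formal observables} are $\hat m$ and the same entries for $\hat\Phi$.

\begin{proposition}\label{obs}
The observables are holomorphic and of polynomial growth in the sectors where \eqref{dbar} was solved. On the ray $u\in e^{-i\theta}\mathbb R_+$:
\begin{enumerate}
\item[(i)] the observables of any two slices differ by $O(e^{-M'|u|})$;
\item[(ii)] each observable has the corresponding formal observable as a Gevrey-$1$ asymptotic expansion.
\end{enumerate}
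\end{proposition}

\begin{proof}
The first statement follows from the bounds on $\tilde\Phi$.

(i) By \eqref{id2}, on the chart $l$ and away from the branch values,
\[
\mu\equiv\mu_l+\sum_k\chi_k(\kappa_k-\kappa_l)+u\,dx\wedge\Upsilon+\text{an exact form}.
\]
By \eqref{id1}, \eqref{id3} and \eqref{Xi}, we get $d\mu\equiv u\,dx\wedge(\Xi-\dd\Upsilon)\equiv0$. Near a branch value $\mu=\mu_b+u\,dx\wedge\Upsilon$, and the same conclusion holds. Stokes' theorem proves (i) for $m$. Near a marked value we have $\partial_s\Phi=\psi\equiv0$.

(ii) All the terms of \eqref{mu} other than $d\chi_b\wedge\Tr(\varphi_bJ)$ are exponentially small. Up to exponentially small errors we may also drop $A$, and replace $P$ on the annuli containing ${\rm supp}\,d\chi_b$ by a truncated Laplace sum of $\hat P$, holomorphic in $X$. Then $\alpha$ becomes $-(\partial_{\bar X}\chi_b)(P-1)G^{-1}$.

Each observable is now a fixed holomorphic function of $P$, defined near $1$ in the Banach space of bounded holomorphic matrices on the annuli. Gevrey-$1$ expansions are stable under such maps. The formal solution of \eqref{dbar} is $(1+\sum\chi_b(\hat P-1))\hat\Phi$, so $\Phi\sim\hat\Phi$ and $J\sim\hat J$. Finally
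$\sum_b\int d\chi_b\wedge\Tr(\varphi_b\hat J)=-2\pi i\,\hat m$.
\end{proof}

\section{Proof of the main theorem}

Let $\hat f$ be a formal observable. We first prove the two assertions of Theorem \ref{main} for $\hat f$. All estimates are locally uniform in $\nu$ outside the theta divisor. The sets $\Omega_M$ and the good directions do not depend on $\nu$.

\subsection{Analytic continuation}\label{cont}

Suppose that the segment $(0,M]e^{i\theta}$ misses $\Omega_M$, and let $M'<M$. We rotate the $u$ and $\zeta$ planes so that $\theta=0$. For small $\varepsilon$, the cone $\cC=\{|\arg\zeta|<2\varepsilon\}$ satisfies \eqref{free}. Choose a family whose two end slices lie in the subcones $|\arg\zeta\mp\varepsilon|<\varepsilon/4$. Their observables $f_\pm$ are holomorphic and of polynomial growth for $|u|\geq R$, $|\arg u\pm\varepsilon|\leq(\pi-\varepsilon)/2$. Put
\[
g_\pm(\zeta)=\int_R^\infty f_\pm(u)\,e^{u\zeta}\,du,\qquad\Re\zeta<0 .
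\]
Rotating the contour continues $g_\pm$ to the complement of the sector $|\arg\zeta\mp\varepsilon|\leq\varepsilon/2$. By Proposition \ref{obs}(i), $g_+-g_-$ extends from $\Re\zeta<0$ to a holomorphic function $g_0$ on $\Re\zeta<M'$.

Let $g$ equal $g_+$ in the lower half-plane and $g_-+g_0$ in the upper half-plane. It is holomorphic on $\{\Re\zeta<M'\}\setminus[0,M')$, and it continues across $(0,M')$ from both sides. Its jump across $(0,M')$ is therefore analytic.

By Proposition \ref{obs}(ii), $\Bo\hat f$ converges near $0$, and for small $c>0$
\[
f_+(u)=\int_0^ce^{-uw}\,\Bo\hat f(w)\,dw+O(e^{-c'u}),\qquad c'>0 .
\]
The transform of this integral is $\int_0^ce^{R(\zeta-w)}\Bo\hat f(w)\,dw/(w-\zeta)$. So the jump of $g$ equals $2\pi i\,\Bo\hat f$ near $0$. Hence \textbf{$\Bo\hat f$ continues analytically along $[0,M')$}.

We record one more consequence. For $M''<M'$, the transform of $f_+-\int_0^{M''}e^{-uw}\Bo\hat f\,dw$ has no jump on $[0,M'')$, so it is holomorphic for $\Re\zeta<M''$. Invert the transform along a contour around the positive axis, and push the contour to the right. With Proposition \ref{obs}(i), this gives for the observable $f$ of any slice, and any $\epsilon>0$,
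\begin{equation}\label{lap}
f(u)=\int_0^{M''}e^{-uw}\,\Bo\hat f(w)\,dw+O\big(e^{-(M''-\epsilon)u}\big),\qquad u\to+\infty .
\end{equation}

Now let $r(\theta)$ be the supremum of the $M$ for which $(0,M]e^{i\theta}$ misses $\Omega_M$. We have continued $\Bo\hat f$ along $[0,r(\theta))e^{i\theta}$. If $r=r(\theta)$ is finite, the ray contains a point of $\Omega_{r+1}$ of modulus at most $r$. In particular only finitely many directions have $r(\theta)$ below any given bound. On each such ray, an integer multiple of that point has modulus in $[r/2,r]$. These multiples form a closed discrete set $\Omega\subset\Gamma\setminus\{0\}$, and (i) holds for $\hat f$.

\subsection{Exponential growth}

Let $\theta_0$ be good and let $M\geq5$ be an integer. Take $M'=M-1$ and $|\theta-\theta_0|\leq\frac12e^{-DM}$. Let $\cC$ be the cone of axis $\theta$ and half-angle $\frac12e^{-DM}$, and rotate again so that $\theta=0$. By Lemma \ref{trees}(b), we can take $\rho$ so small that $A'$ vanishes on $\Delta(4\rho)$.

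We now let the walls become thin. Let $f_\eta$ be the observable of the slice with direction $0$ and density $\eta^{-1}\beta(\vartheta/\eta)$, where $\beta$ is fixed and supported in $(-1,1)$.

Join this slice to a fixed one of the same kind, by interpolating the densities linearly. The operator $H$ is then independent of $\eta$, and by \eqref{fix} $A$ is a polynomial of bounded degree in the density. The derivatives of the coefficients of $A$, up to any fixed order, are thus bounded by powers of $1/\eta$ wherever $\ell\geq\delta$. They enter $\alpha$ and $\alpha_s$ only together with a factor $e^{-u\zeta}$ of mass at least $\delta$. Hence the proof of Proposition \ref{obs}(i) applies for real $u\geq C_M\log(1/\eta)$, and the negligible terms are at most $\eta^{-C_M}e^{-(M-1)u}$. Here and below $C_M$ may depend on $M$ and $\theta$, but not on $\eta$.

\begin{proposition}\label{unif}
There are $R,C\geq1$, independent of $M$, $\theta$ and $\eta$, with the following property. There is a holomorphic function $f^\sharp_\eta$ on the sector
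\[
\mathcal V_\eta=\{u:\ \Re(ue^{i\vartheta})\geq R\ \text{ for all }|\vartheta|\leq\eta\}
\]
such that $|f_\eta^\sharp(u)|\leq e^{CM}|u|$ on $\mathcal V_\eta$, and $|f^\sharp_\eta-f_\eta|\leq\eta^{-C_M}e^{-(M-1)u}$ for real $u\geq C_M\log(1/\eta)$.
\end{proposition}

The proof is in appendix \ref{AppC}. Put
\[
L(u)=\int_0^{M-2}e^{-u\zeta}\,\Bo\hat f(\zeta)\,d\zeta,\qquad r_\eta=\frac{f^\sharp_\eta-L}u,\qquad w=u-\frac R{\cos\eta}.
\]
Then $|r_\eta|\leq C_M$ on $\mathcal V_\eta$. Apply \eqref{lap} to the fixed slice and use the estimates above. We get $|r_\eta|\leq C_Me^{-(M-3)w}$ for real $w\geq T$, where $T=O(\log(1/\eta))$.

On $\mathcal V_\eta$ slit along $w\in[T,\infty)$, consider the subharmonic function
\[
\log\frac{|r_\eta|}{C_M}+(M-3)\Big(\Re w-\tan\eta\,\Re\sqrt{T^2-w^2}\Big).
\]
It is non-positive on the slit. It is also non-positive on the sides $\Re w=|\Im w|\tan\eta$, because $\Re\sqrt{T^2-w^2}\geq|\Im w|$. It grows at most linearly, and the two ends of the domain have angles less than $\pi/2$. By the Phragm\'en--Lindel\"of principle it is non-positive everywhere.

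Let $\eta\to0$, and note that $T\tan\eta\to0$. By Montel's theorem, a subsequence of $f^\sharp_\eta$ converges on $\Re u>R$ to a function $f^\sharp$ with
\[
|f^\sharp|\leq e^{CM}|u|,\qquad|f^\sharp-L|\leq C_M|u|\,e^{-(M-3)\Re u}.
\]
By the second bound, for $0\leq\zeta\leq M-3$ the threefold primitive of $\Bo\hat f$ from $0$ equals
\[
\frac1{2\pi i}\int_{\Re u=R+1}e^{u\zeta}f^\sharp(u)\,\frac{du}{u^3}.
\]
By the first bound it is at most $e^{C'M}$, with $C'$ independent of $M$ and $\theta$.

Undo the rotation. The bound holds throughout the sector $|\arg\zeta-\theta_0|\leq\frac12e^{-DM}$, $|\zeta|\leq M-3$, where the primitive is holomorphic. For $t\geq1$ take $M=\lceil t\rceil+4$, and apply Cauchy's estimate on the disc of radius $\frac14e^{-DM}$ around $te^{i\theta_0}$. We obtain $|\Bo\hat f(te^{i\theta_0})|\leq e^{C''t}$, which is (ii) for $\hat f$.

\subsection{Back to the topological recursion}

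Consider the class of series that satisfy (i) for the set $\Omega$, and (ii) for the good directions. The domain in (i) is star-shaped, and products of series correspond to convolutions along rays. So this class is an algebra. It is stable under exponentials, and under inversion of series with non-zero constant term \cite{MS}. It is also stable under integration in $u$ of series of order $u^{-2}$, since this divides the Borel transform by $-\zeta$.

The formal observables belong to the class. Hence so do $\tau$, $\tau\hat m$ and $\tau\cW_n(p_1,\dots,p_n)$, with bounds locally uniform outside the theta divisor. By Proposition \ref{formal}, their coefficients are entire in $\nu$. Near a point of the divisor, apply Cauchy's formula on a small circle that avoids the divisor, in a generic complex direction. This shows that they belong to the class locally uniformly on all of $\CC^{\mathfrak g}$.

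We may therefore integrate over $[0,1]^{\mathfrak g}$. Since $\int\tau\,d\nu=1+O(\hbar)$, the series $\langle\hat m\rangle$ and $\langle\cW_n\rangle$ belong to the class. By Proposition \ref{formal}, so do $F$ and $W_n$. This proves Theorem \ref{main}. \qed

\subsection{Conclusion and outlook}

In almost every direction, the genus expansion of a mirror curve determines an analytic function by Borel summation. This holds for all moduli satisfying the three hypotheses, and for every integral choice of $\mathcal A$-cycles.

Several questions remain. We have not continued $\Bo F$ beyond the cut plane, and we have not determined which periods are actual singularities. The exceptional set in (ii) may be larger than the set of singular directions, and it may contain a given direction such as that of real $g_s$. The conjectural formula for the Stokes jumps in terms of Donaldson--Thomas invariants \cite{IM} is not proved here. In our setting these jumps come from trees ending at a null exponent or at a branch value with $v(b)=0$, so the next step is to solve the Maurer--Cartan equation in their presence.

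\appendix

\section{Proof of Proposition \ref{formal}}\label{AppA}

\underline{A determinant}. Split the Laurent series in $z$ at the ramification points into regular and polar parts, $\mathcal H_+\oplus\mathcal H_-$. The space $\hat P^{-1}\mathcal H_+$ is the graph of a map $\mathsf a:\mathcal H_+\to\mathcal H_-$ of order $\hbar$, independent of $\nu$. Modulo any power of $\hbar$, the poles of $\hat P^{\pm1}$ have bounded order, so $\mathsf a$ is a finite matrix.

A polar part determines a global meromorphic section of $\mathcal L$. Let $\mathsf S:\mathcal H_-\to\mathcal H_+$ give its regular part, and let ${\rm ev}_p$ give its value at $p$. The entries of $\mathsf S$ are Taylor coefficients of $S$, with the diagonal pole removed. The section $K(\cdot,q)$ has the same pole at $q$ as $S(\cdot,q)$, and its Laurent series lie in the graph of $\mathsf a$. Hence
\[
K(p,q)=S(p,q)+{\rm ev}_p\,(1-\mathsf a\mathsf S)^{-1}\mathsf a\,S(\cdot,q).
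\]
Put $\tau_1=\Theta(\nu)\det(1-\mathsf a\mathsf S)$. By the Schur complement formula, $\tau_1\det K(p_i,q_j)$ is $\Theta(\nu)$ times a bordered determinant. Expand it in the minors of $\mathsf a$. It is then obtained from the functions
\[
\Theta(\nu)\det S(p'_i,q'_j)=\Theta\Big(\nu+\sum_i\int_{q'_i}^{p'_i}\mathsf w\Big)\,
\frac{\prod_{i<j}\mathsf e(p'_i,p'_j)\,\mathsf e(q'_j,q'_i)}{\prod_{i,j}\mathsf e(p'_i,q'_j)}
\]
by linear operations. The primed points are the $p_i,q_j$ together with auxiliary points. The operations subtract poles and take Taylor coefficients in the auxiliary points. They depend neither on $\nu$ nor on the list of the $p_i,q_j$.

The displayed equality is Fay's identity \cite{Fay}. Its right side is entire and $\ZZ^{\mathfrak g}$-periodic. Adding a pair $(r,r)$, with the diagonal pole removed, acts on it as
\[
\sum_j\mathsf w_j(r)\,\partial_{\nu_j}+\sum_id_r\log\frac{\mathsf e(r,p'_i)}{\mathsf e(r,q'_i)} .
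\]
The last sum has zero $\mathcal A$-periods. Consequently $\tau_1\cW_n$ is entire and periodic, and
\begin{equation}\label{Aper}
\oint_{r\in\mathcal A_j}\tau_1\,\cW_{n+1}(r,I)=\partial_{\nu_j}\big(\tau_1\cW_n(I)\big),\qquad \cW_0=1 .
\end{equation}

\noindent\underline{Comparison with $\tau$}. By \eqref{Pu}, $\hat\Phi^{-1}\partial_u\hat\Phi+\hat\Phi^{-1}\varphi\hat\Phi$ is holomorphic at the branch values. Hence
\[
\hat\Phi^{-1}\partial_u\hat\Phi(X)=-\sum_b\Res_{X'\to b}\frac{(\hat\Phi^{-1}\varphi\hat\Phi)(X')\,dX'}{X-X'} .
\]
Since $\partial_u\hat J=\hat\Phi\,d(\hat\Phi^{-1}\partial_u\hat\Phi)\,\hat\Phi^{-1}$, this gives
\[
\partial_u\cW_1(p)=\sum_a\Res_{r\to a}\varphi(r)\big(\cW_2(p,r)-\cW_1(p)\cW_1(r)\big).
\]
Integrate over $p\in\mathcal A_j$ and use \eqref{Aper}. We get $\partial_{\nu_j}(\partial_u\log\tau_1-\hat m)=0$. So $m_1$ and $\tau/\tau_1$ are independent of $\nu$, and we may replace $\tau_1$ by $\tau$ above.

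\medskip
\noindent\underline{Loop equations}. Let $p$ be near a ramification point. In the matrix defining $\cW_{n+2}(p,\sigma p,I)$, add $u\lambda(p)+c\,dt$ and $u\lambda(\sigma p)+c\,dt$ to the first two diagonal entries, where $c$ is a parameter. The upper left block becomes the corresponding block of $\hat J+u\Lambda+c\,dt$.

Multiply the first two rows by $\hat P$ and the first two columns by $\hat P^{-1}$. Since $\hat P\hat\Phi$ is holomorphic, \eqref{Phat} shows that all entries become holomorphic in $t$. The coefficients of $c^1$ and $c^0$ in the determinant give
\begin{align*}
\cW_{n+1}(p,I)+\cW_{n+1}(\sigma p,I)&=O(1)\,dt,\\
\cW_{n+2}(p,\sigma p,I)+u\lambda(p)\,\cW_{n+1}(\sigma p,I)+u\lambda(\sigma p)\,\cW_{n+1}(p,I)&=O(1)\,dt^2 .
\end{align*}
These equations are linear, so they hold for the averages $\langle\cW_n\rangle$.

By \eqref{Aper} and periodicity, the averages have zero $\mathcal A$-periods. Apart from the ramification points, their only poles are on the diagonals. The difference $\cW_n-B(p_1,p_2)\cW_{n-2}$ has at most a simple pole at $p_1=p_2$ and is symmetric, so it is regular there.

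\medskip
\noindent\underline{Uniqueness}. The moments whose cumulants are the $W_n$ have all these properties, by the linear and quadratic loop equations of the recursion \cite{EO,BEO}. Let $\mathcal E_{n,k}$ be the coefficient of $\hbar^k$ in the difference of the two families. We have $\mathcal E_{0,k}=0$. We show that $\mathcal E_{n+1,k}=0$ by induction on $k$, and then on $n$.

By the induction hypothesis, $\mathcal E_{n+1,k}(p,I)$ has no diagonal poles. The two loop equations give
\[
(\lambda(p)-\lambda(\sigma p))\,\mathcal E_{n+1,k}(p,I)=O(1)\,dt^2 .
\]
Since $\lambda(p)-\lambda(\sigma p)=4z^2dz$ and $dt^2=4z^2dz^2$, there is no pole at the ramification points either. A holomorphic form with zero $\mathcal A$-periods vanishes. \qed

\section{Proof of Lemma \ref{trees}}\label{AppB}

\underline{Cells}. Around each point of $\cS$, take three copies of a small punctured disc, slit along radii at $120^\circ$ from each other. Cover the rest of $U$ by finitely many discs with closure in $U$. These are the cells. On each cell fix branches of $x$ and of the primitives $\varphi_p$ of $\lambda$. Every exponent is then
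\begin{equation}\label{label}
\zeta=\varphi_p-\varphi_q+2\pi i\,nx+c,\qquad n\in\ZZ,\quad c\in\CC .
\end{equation}
By Hypotheses 1 and 3, $|v|$ is bounded below, uniformly over all non-null exponents, except near the branch values where $v(b)=0$. Away from these, $|dx|\leq C|d\zeta|$. Following a tree from a leaf to its root, we deduce
\begin{equation}\label{poles}
|\Re x|\leq C(1+\ell)\quad\text{on }\cU_\cC .
\end{equation}

Moreover, \emph{an edge of length $l=\int|d\zeta|$ can be cut into at most $C(1+l)$ pieces, each contained in a cell}. Only small discs around branch and marked values need comment. Crossing a fixed annulus costs a fixed length, so it suffices to treat one visit to such a disc. If $v(b)\neq0$, then $\Re(e^{-i\theta}v(b)\,x)$ is monotone during the visit. If $v(b)=0$, then $\Re(e^{-i\theta}z^3)$ is monotone. In both cases the visit splits into two pieces, each lying in a sector of angle less than $240^\circ$. Each piece therefore misses one of the three slits.

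\medskip
\noindent\underline{Pruning}. Fix small discs around the branch values, and call an edge \emph{short} if its length is less than $\delta'$. For small $\delta'$, a short leaf ends in one of the discs of half the radius, and a short edge starting there stays in the full disc. Two short leaves cannot be composed, because their exponents would be $\zeta$ and $-\zeta$, both in $\cC$.

Take a tree of mass at most $j$, where $j\geq1$, with at least two leaves. It has $O(j)$ long edges, and every vertex has a long leaf upstream. Delete the short leaves. The remaining tree has $O(j)$ leaves, hence $O(j)$ trivalent vertices. It also has bivalent vertices, where short leaves were attached.

Call a \emph{run} a maximal chain of bivalent vertices joined by short edges. An edge outside the runs is long, or is adjacent to a trivalent vertex or to the root. So there are $O(j)$ such edges and $O(j)$ runs. A run stays in the disc around one branch value $b$, and $v(b)$ and $\zeta(b)$ are constant along it. On a cell adjacent to $b$, an exponent is determined by $p$, $q$, $v(b)$ and $\zeta(b)$.

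\medskip
\noindent\underline{Counting}. The root exponent is thus obtained from primary exponents by $O(j)$ operations of three kinds: a change of cell, a composition, or a run. Each operation has a bounded number of possible outcomes. Hence the root exponent belongs to a set $\mathcal Z_j$ of at most $e^{Cj}$ exponents on cells, and this set does not depend on the cone. In \eqref{label}, the elements of $\mathcal Z_j$ have $|n|\leq Cj$.

For integers $j\geq1$, let $\Omega'_j$ consist of the non-zero numbers of two kinds: constants of null elements of $\mathcal Z_j$, and limits of elements of $\mathcal Z_j$ at branch or marked values. Define $\Omega_j\subset\Omega'_j$ in the same way, but using only the branch values with $v(b)=0$. Then $\Omega_j\subset\Gamma$. Put $\Omega_M=\Omega_{\lceil M\rceil}$.

\medskip
\noindent\underline{Proof of (a)}. We have just proved finiteness, and \eqref{poles} deals with $0$ and $\infty$. A null exponent would give a point of $\overline\cC\cap\{\ell\leq M\}\cap\Omega_M$. So would a sequence of roots with $\delta\leq\ell\leq M$ tending to a marked value, or to a branch value with $v(b)=0$. Both are excluded by \eqref{free}.

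\medskip
\noindent\underline{Good directions}. In the $x$-plane, the curves $\frac43z^3\in e^{i\theta}\mathbb R_+$ leave $b$ with arguments $\frac23\theta+{\rm const}$, modulo $2\pi/3$. An edge with $v(b)\neq0$ passes near $b$ with argument close to $\theta-\arg v(b)$. These directions are parallel only if $\theta=3\arg v(b)+{\rm const}$, modulo $\pi$. The values $v(b)$ lie in finitely many cosets of $2\pi i\ZZ$. So the set of such $\theta$ has a countable closure $\mathcal T$.

We call $\theta_0$ good if $\theta_0\notin\mathcal T$ and if, for some $D$,
\[
{\rm dist}(\theta_0,\arg\omega)\geq2e^{-Dj}\qquad\text{for all }j\geq1,\ \omega\in\Omega'_j .
\]
For every $\epsilon>0$, the sum $\sum_je^{Cj}(4e^{-Dj})^\epsilon$ tends to $0$ as $D\to\infty$. Hence the other directions form a set of Hausdorff dimension zero.

\medskip
\noindent\underline{Proof of (b)}. Condition \eqref{free} is immediate. Consider a root of mass $\ell\in[\delta,M]$ near a branch or marked value $b$, and let $j=\lceil\ell\rceil$. Either $\zeta(b)=0$, or the arguments of $\zeta$ and $\zeta(b)$ differ by at least $e^{-Dj}$. In both cases
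\[
\tfrac12\delta\,e^{-Dj}\leq|\zeta-\zeta(b)|\leq Cj\,|X-b| .
\]
Together with \eqref{poles}, this gives the bound on the distance to $\cS$.

To bound the number of leaves, it suffices to bound the number of vertices in a run. We may enlarge $D$, and we may repeat the pruning with smaller discs and a smaller $\delta'$, depending on $\theta_0$. A run has $v(b)\neq0$, since otherwise it would contain a null exponent. Its tangent stays close to one direction. As $\theta_0\notin\mathcal T$, this direction is uniformly transverse to the sides of thin straight sectors containing the short leaves, three for each ramification point. So the run crosses each of these sectors at most once.

Within a sector, composition on the left with its primary exponent changes the first index from $\sigma p$ to $p$. This can happen only once, and the same holds on the right. A run therefore has at most six vertices for each ramification point. \qed

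\section{Proof of Proposition \ref{unif}}\label{AppC}

We work on one slice. In this appendix the constants $C$ are independent of $M$, $\theta$ and $\eta$. Since $A'$ vanishes on $\Delta(4\rho)$, the operator $H$ is plain integration along the lines $\Im\zeta={\rm const}$. Before the final cutoff, \eqref{fix} gives $A=\sum_{n\geq1}A^{(n)}$, where
\begin{gather*}
g_1=\dd A^0,\qquad A^{(1)}=A^0-Hg_1,\\
g_n=\sum_{i+j=n}A^{(i)}\wedge A^{(j)},\qquad A^{(n)}=-Hg_n\qquad(n\geq2).
\end{gather*}

\subsection{Intersections of walls}

Call an \emph{arc} a connected piece, within one cell, of a curve on which $\Im(e^{-i\vartheta}\zeta)$ is constant, for some $\vartheta$ and some non-null exponent. By \eqref{label}, an arc lies in a set
\[
\big\{X:\ \Im\big(c_1(\varphi_p-\varphi_q)+c_2x\big)=c_3\big\}.
\]
On a slit disc, $\varphi_p$ is a convergent Puiseux series plus, at $0$ and $\infty$, a polynomial in $\log X$. So these sets form a definable family in the structure $\mathbb R_{\rm an,exp}$, with parameters $c_1,c_2,c_3$. This structure is o-minimal \cite{DM}. In particular, the members of a definable family have a bounded number of connected components.

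It follows that two arcs have at most $C$ transverse intersections, and that an arc meets almost every line at most $C$ times. By Crofton's formula, arcs are \emph{regular}: their length inside any disc of radius $r$ in the $X$-plane is at most $Cr$.

\subsection{The weight of the network}

Give the lines $E_p$ Hermitian metrics that are flat near $\cS$. Parallel transport within a cell is then bounded. For a wall two-form $g$, put $\|g\|_R=\sum_\zeta\int e^{-R\ell}|g_\zeta|$.

The form $Hg$ is a superposition, with respect to the measure $|g|$, of the currents of integration along horizontal half-lines. Each half-line carries a flat section of norm one at its origin. Similarly, $A^0$ is a superposition of radial segments, of bounded total weight. By appendix \ref{AppB}, a segment of length $l$ consists of at most $C(1+l)$ arcs. So the norm of a flat section grows along it by at most $e^{C(1+l)}$. Two segments of lengths $l_1,l_2$ cross transversally at most $C(1+l_1)(1+l_2)$ times.

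By the area formula, the integral of the absolute value of a wedge product of two such superpositions is at most the weighted number of transverse crossings. Masses add at a crossing. Hence, for a large fixed $R_0$,
\begin{equation}\label{bilinear}
\|Hg\wedge Hg'\|_{R_0}\leq C\,\|g\|_{R_0}\,\|g'\|_{R_0}.
\end{equation}
This holds even if absolute values are taken before summing over pairs of exponents. It also holds with $A^0$ in place of $Hg$ and $1$ in place of $\|g\|_{R_0}$, and likewise for the second factor.

The Catalan recursion now gives $\|g_n\|_{R_0}\leq C^n$. The form $g_n$ is carried by roots of trees with $n$ leaves and mass at least $\delta$. On these roots $\ell\geq n/C$, by Lemma \ref{trees}(b). Therefore
\begin{equation}\label{small}
\sum_n\|g_n\|_R\longrightarrow0\quad\text{as }R\to\infty,\quad\text{uniformly in }M,\theta,\eta .
\end{equation}

\subsection{Solving the $\bar\partial$-problem}

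Say that a measure on $\CC$ has \emph{weight} at most $\mathsf k$ if it is a superposition of arc length measures on uniformly regular arcs, with respect to a measure of total mass at most $\mathsf k$.

David's theorem \cite{Dav} states that the maximal Cauchy integral is bounded on $L^p$ of a regular curve, for $1<p<\infty$. The norm depends only on $p$ and on the regularity constant. Two regular arcs can be joined into one regular curve, so the same bound holds from one arc to another. Now let $\varpi,\varpi'$ be absolutely continuous measures with bounded densities and weights at most $\mathsf k,\mathsf k'$. Minkowski's and H\"older's inequalities give
\begin{equation}\label{David}
\Big\|\int\frac{f(X')\,d\varpi(X')}{X-X'}\Big\|_{L^p(\varpi')}\leq C_p\,\mathsf k^{1-1/p}\,\mathsf k'^{\,1/p}\,\|f\|_{L^p(\varpi)} .
\end{equation}

Let $u\in\mathcal V_\eta$. On the walls, $|e^{-u\zeta}|\leq e^{-R\ell}$. The matrices $G^{\pm1}$, and the change from flat frames to the trivialization of $E$, are bounded by powers of $1/{\rm dist}(X,\cS)$. On a wall of mass $\ell\geq\delta$ this costs at most $e^{C\ell}$, by Lemma \ref{trees}(b). The remaining contribution to $\alpha$ is $-(\partial_{\bar X}\chi_b)(P-1)G^{-1}$, which is $O(1/R)$ by \eqref{Pbound}.

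By \eqref{small}, the measure $|\alpha|\,d^2X$ is therefore dominated by a measure $\varpi$ whose weight tends to $0$ as $R\to\infty$, uniformly. Its support is at distance at least $e^{-CM}$ from $\cS$.

Fix $R$ so large that the operator $f\mapsto\bar\partial^{-1}(\alpha f)$ has norm at most $1/2$ on $L^8(\varpi)$. This is possible by \eqref{David}. The homogeneous form of \eqref{dbar} then has no non-zero solution. By the Fredholm alternative, \eqref{dbar} has a unique smooth solution, holomorphic in $u\in\mathcal V_\eta$. The same argument solves $\partial_{\bar X}\Phi'=\Phi'\alpha$ with $\Phi'(\infty)=1$. By Liouville's theorem, $\Phi'=\tilde\Phi^{-1}$.

Choose a cutoff $\chi_*$ equal to $1$ near the supports of $A'$, of $\alpha$ and of the first two sums in \eqref{mu}. We can take it supported at distance at least $e^{-CM}$ from $\cS$, with gradient at most $e^{CM}$. Let $\varpi'$ be the sum of $\varpi$, of the area measure on ${\rm supp}\,\chi_*$, and of $\sum_\zeta|A_\zeta|\,d^2X$ restricted to that set. Its weight and its total mass are at most $e^{CM}$. Then \eqref{David} gives
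\begin{equation}\label{L8}
\|\tilde\Phi^{\pm1}\|_{L^8(\varpi')}\leq e^{CM}.
\end{equation}
At the marked values, the formula $\tilde\Phi=1-\bar\partial^{-1}(\alpha\tilde\Phi)$ now bounds $\Phi$ and $\partial_X\Phi$ by $e^{CM}$. For these observables we take $f^\sharp_\eta=f_\eta$.

\subsection{The observable $m$}

Put $\mathcal D=\tilde\Phi^{-1}(\partial_X+\chi_*\alpha_X)\tilde\Phi$. It is smooth and vanishes at infinity. Wherever $J$ occurs in \eqref{mu}, we have $J=\Phi\mathcal D\Phi^{-1}dX$. Moreover
\[
\partial_{\bar X}\mathcal D=\tilde\Phi^{-1}\Big(\chi_*\,G(\dd'A+\mathsf R)_{\bar XX}G^{-1}+\alpha_X\,\partial_{\bar X}\chi_*\Big)\tilde\Phi .
\]
Let $\mathcal D^\sharp$ be the Cauchy transform of the right side with $\mathsf R$ omitted. Define $f^\sharp_\eta$ like $m$, with $\mathcal D$ replaced by $\mathcal D^\sharp$. Since $\mathsf R$ is negligible, $f^\sharp_\eta-f_\eta$ satisfies the required estimate on the real axis.

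The remaining terms in the bracket, multiplied by $d^2X$, are dominated by $e^{CM}|u|\,\varpi'$. By \eqref{L8}, \eqref{David} and H\"older's inequality,
\[
\|\mathcal D^\sharp\|_{L^4(\varpi')}\leq e^{CM}|u|,\qquad\|\Phi\mathcal D^\sharp\Phi^{-1}\|_{L^2(\varpi')}\leq e^{CM}|u| .
\]
On the supports involved, $\zeta$, $d\zeta$, $\varphi_k$, $\Lambda_k$, $d\chi_k$ and the multipliers defining $N$ and $Z$ are at most $e^{CM}$. So the first two sums in \eqref{mu} contribute at most $e^{CM}|u|$.

Finally, by \eqref{Xi}, \eqref{bilinear} and \eqref{small}, the coefficients of $\Xi$ have total $L^1$ norm at most $e^{CM}$. Hence $\Upsilon$ is a superposition of straight segments in the $x$-plane, of length $O(M)$ and total weight at most $e^{CM}$. On them $|e^{-u\zeta}|\leq1$. So $u\,dx\wedge\Upsilon$ also contributes at most $e^{CM}|u|$. \qed

\end{document}
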